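\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Sy}{\mathbb S}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Oinfty}{\Omega^{\infty}}
\newcommand{\Sinfty}{\Sigma^{\infty}}
\newcommand{\sm}{\wedge}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title[A doubly exponential connectivity theorem]{A doubly exponential connectivity theorem for the Hurewicz map of an infinite loopspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a connective spectrum. Kuhn showed that a class in $\pi_d(X)$ of mod $p$ Adams filtration $s$ can have nonzero Hurewicz image in $H_d(\Oinfty X;\Z/p)$ only if $d$ is at least exponential in $s$. We show that $d$ must be doubly exponential in $s$: at least $p^{p^{s-3}}$ if $p$ is odd, and at least $2^{2^{s-5}}$ if $p=2$.

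For a finite spectrum $X$ the same method bounds $s$ independently of $d$, proving a conjecture of Kuhn in this case. Taking $X$ to be the sphere, we obtain the odd primary Curtis conjecture.

The main tool is a synthetic spectrum whose successive layers are the duals of $A/\!/A(n)$, $A/\!/A(n-1)$, and so on. It stands in for a spectrum with cohomology $A/\!/A(n)$, which does not exist when $n$ is large.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. Spectra are localized at $p$, homology has $\Z/p$ coefficients, and $A$ is the Steenrod algebra. Our subject is the Hurewicz map
$$ h_*: \pi_d(X) \ra H_d(\Oinfty X), \qquad d>0, $$
of a spectrum $X$.

The stable Hurewicz map kills every class of positive Adams filtration, but $h_*$ need not. At $p=2$, for example, the generator of $\pi_8(ko)$ has Adams filtration 4, and it is nonzero in $H_8(BO)$ because the octonionic Hopf bundle has $w_8 \neq 0$. We ask how high the filtration of a class seen by $h_*$ can be.

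Let $S(1)$ be the fiber of $S \ra H\Z/p$, and let $X(s) = S(1)^{\sm s} \sm X$. A map into $X$ has \emph{Adams filtration at least $s$} if it lifts to $X(s)$. Such maps $S^d \ra X$ form the subgroup $F_s\pi_d(X)$.

Kuhn's Lifting Theorem \cite{kuhn}, for the ring spectrum $H\Z/p$ and connective $X$, says that $\Sinfty \Oinfty X(s) \ra H\Z/p \sm \Sinfty \Oinfty X$ lifts to $H\Z/p \sm I^{p^s}(X)$. Here $I^k(X)$ is the $k$th power of the augmentation ideal of $\Sinfty (\Oinfty X)_+$, and it is $(ck-1)$--connected if $X$ is $(c-1)$--connected. This has the following consequence.

\begin{thm}[Kuhn] \label{kuhn thm}
If $X$ is $(c-1)$--connected with $c>0$, then the map $H_d(\Oinfty X(s)) \ra H_d(\Oinfty X)$ is zero for $0<d<cp^s$.
\end{thm}

In particular $h_*$ vanishes on $F_s\pi_d(X)$ when $0<d<cp^s$. This is Kuhn's Connectivity Theorem, and it is the best bound for general spectra that we know of.

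\begin{rem}
The exponent $p^s$ in the Lifting Theorem is best possible. Multiplication by $p^s$ on $bu$ has Adams filtration at least $s$. On $H_*(BU) = \Z/p[x_1,x_2,\dots]$ it sends $x_{p^s}$ to $x_1^{p^s}$, a nonzero class of degree $2p^s$. Any improvement therefore has to use that the homology class in question is spherical.
\end{rem}

\subsection{The main theorem}

For spherical classes, we show that the range of vanishing is far larger. Let $\kappa = 5$ if $p=2$, and let $\kappa=3$ if $p$ is odd.

\begin{thm}[Doubly Exponential Connectivity Theorem] \label{main thm}
Let $X$ be a connective spectrum, and let $s \geq \kappa$. If $\alpha \in F_s\pi_d(X)$ and
$$ 2 \leq d < p^{\,s-1+p^{s-\kappa}}, $$
then $h_*(\alpha) = 0$ in $H_d(\Oinfty X)$.
\end{thm}

Thus the filtration of a class in degree $d$ with nonzero Hurewicz image is at most $\log_p\log_p d + O(1)$, rather than $\log_p d + O(1)$. No finiteness hypothesis is placed on $X$. For $p=2$ and $s=10$, the range $d<2^{10}$ given by Theorem \ref{kuhn thm} for 0--connected spectra becomes $d<2^{41}$. For $p=3$ and $s=6$, the range $d<3^6$ becomes $d<3^{32}$.

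Here is the idea. The class $h_*(\alpha)$ is controlled by the composite $T(d) \ra S^d \ra X$, where $T(d)$ is a dual Brown--Gitler spectrum \cite{glm}. In Adams filtration $s$, maps out of $T(d)$ involve only Steenrod operations of degree up to roughly $d/p^{s-1}$. One would therefore like to replace $A$ by the finite subalgebra $A(n)$, with $p^n$ about $d/p^s$. Over $A(n)$ the composite is algebraically trivial once $d$ exceeds a constant times $np^{n+1}$, and this happens when $p^s$ is large compared to $\log_p d$.

The difficulty is that a map which is trivial in $\Ext$ may be essential in higher filtration. Smashing with a spectrum whose cohomology is $A/\!/A(n)$ would deal with all filtrations at once, but the Hopf invariant one differentials rule out such a spectrum for large $n$. We construct instead a synthetic spectrum whose $j$th layer is dual to $A/\!/A(n-j)$ (Proposition \ref{tower prop}). Shrinking the algebra by one step in each layer makes the obstructions vanish. It also costs nothing, since each increase in filtration divides the degree of the relevant operations by $p$.

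Theorem \ref{main thm} is proved in \S\ref{proof sec}, using the material recalled in \S\ref{background sec}.

\subsection{Applications: finite spectra}

If the homology of $X$ is bounded above, then the filtration is bounded independently of the degree.

\begin{thm}[Bounded Filtration Theorem] \label{finite thm}
Let $X$ be a connective spectrum with $H_i(X)=0$ for $i>a$, and let $d \geq \max\{2,9a\}$. Then $h_*$ vanishes on $F_3\pi_d(X)$ if $p$ is odd, and on $F_6\pi_d(X)$ if $p=2$.
\end{thm}

At odd primes $F_3$ cannot be replaced by $F_2$, as $\beta_1 \in \pi_*(S)$ shows. The theorem should be compared with H\uppercase{}ung's generalized spherical class conjecture (see \cite{hung powell}), which predicts vanishing on $F_3$ for suspension spectra at $p=2$.

Kuhn's Finiteness Theorem \cite{kuhn} treats spectra whose cohomology is finitely presented over $A$. He conjectured that $h_*$ vanishes above some Adams filtration whenever $H^*(X)$ is merely finitely generated. Finite spectra are the basic examples which satisfy the second hypothesis and not the first.

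\begin{thm} \label{conj thm}
Kuhn's conjecture holds for every finite spectrum $X$, connective or not: there is an $s$ such that $h_*$ vanishes on $F_s\pi_d(X)$ for all $d>0$.
\end{thm}

Both theorems are proved in \S\ref{apps sec}. The plan of playing a vanishing line against an exponential bound is taken from the proof of Kuhn's Finiteness Theorem.

\subsection{Applications: the Curtis conjecture at odd primes}

Curtis \cite{curtis} conjectured that only classes of Hopf or Kervaire invariant one have nonzero image in $H_*(QS^0;\Z/2)$. A proof is given in a recent preprint of OpenAI \cite{openai curtis}. That argument is specific to spheres at the prime 2, and goes through Dickson algebras and the last nonzero homology suspension of a spherical class. In that case it gives more than Theorem \ref{finite thm}. We make no use of it.

The analogous conjecture at odd primes goes back to Wellington \cite{wellington}; see also \cite{chon nhu}. We prove it in \S\ref{sphere sec}. Recall the classes $h_0$ and $b_i$ in the Adams spectral sequence of the sphere, of filtrations 1 and 2 and in stems $2p-3$ and $2(p-1)p^{i+1}-2$.

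\begin{thm} \label{curtis thm}
Let $p$ be odd and $d>0$. If $\alpha \in \pi_d(S)$ has nonzero image in $H_d(QS^0)$, then $\alpha$ is detected by a nonzero multiple of $h_0$ or of some $b_i$. For $p \geq 5$, the Hurewicz image in positive degrees is spanned by $h_*(\alpha_1)$ and $h_*(\beta_1)$.
\end{thm}

Both $h_*(\alpha_1)$ and $h_*(\beta_1)$ are nonzero, since these elements are the bottom classes of the two factors in $Q_0S^0 \simeq \operatorname{Im} J \times \operatorname{Cok} J$. For $p=3$, the preprint \cite{openai kervaire} asserts that only $b_0$, $b_2$ and $b_3$ survive. Granting this, the image is finite in that case too.

\begin{rem}
The statement one would most like is that a single $s$ works for all connective $X$ and all $d>0$. We have neither proved nor disproved this, and Kuhn's conjecture remains open in general. Our second logarithm comes from the factor $m$ in Lemma \ref{free lem}, and that lemma is sharp. We also treat only mod $p$ homology, whereas the Lifting Theorem applies to many other homology theories.
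\end{rem}

\section{Background material} \label{background sec}

\subsection{The algebras $A(m)$}

If $p=2$, $A(m)$ is generated by the $Sq^{2^j}$ with $j \leq m$. If $p$ is odd, it is generated by $\beta$ and the $P^{p^j}$ with $j<m$. Let $V(m) \subset A_*$ be the comodule dual to $A/\!/A(m)$, and let $\bar V(m) = V(m)/(\Z/p)$. Then $\bar V(m)$ is zero in degrees below
$$ q_m = 2(p-1)p^m. $$
When $p=2$, it is one dimensional in degree $q_m = 2^{m+1}$, and is otherwise zero in degrees below $3\cdot 2^m$.

For comodules, $\Ext^{b,t}(M,N)$ means $\Ext^b(\Sigma^t M,N)$, and $t-b$ is called the stem. The change of rings isomorphism reads
$$ \Ext_{A_*}^{b,t}(M,V(m) \otimes N) \cong \Ext_{A(m)_*}^{b,t}(M,N). $$

\begin{lem} \label{line lem}
$\Ext_{A(m)}^{b,*}(\Z/p,\Z/p)$ is zero in stems above $b(p^{m+1}-2)$. If $p$ is odd and $b=3$, it is zero in stems above $2(p+1)p^m-6$.
\end{lem}

\begin{proof}
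Use the May spectral sequence \cite[\S3.2]{ravenel book}. For $p=2$, its $E_1$--term is generated by classes $h_{i,j}$ of filtration 1 and stem at most $2^{m+1}-2$. For odd $p$, it is generated by classes $a_i$ and $h_{i,j}$ of filtration 1 and stem at most $2p^m-2$, together with classes $b_{i,j}$ of filtration 2 and stem at most $2p^{m+1}-2p-2$.
\end{proof}

\subsection{Brown--Gitler modules and spectra}

The Brown--Gitler module $J(d)$ is the unstable $A$--module such that $\Hom_A(M,J(d))$ is naturally dual to $M^d$, for unstable $M$. We use the following standard facts; see \cite[Chapter 2]{schwartz}. The module $J(d)$ is finite, and its top nonzero degree is $d$, where it is one dimensional. For $d \geq 2$ it is acyclic with respect to the Bockstein. For $d \geq 1$ there is an injection $\Sigma J(d) \ra J(d+1)$. This is an isomorphism unless $d+1 = 2pi+2\varepsilon$ with $\varepsilon \in \{0,1\}$, in which case there is an exact sequence
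\begin{equation} \label{mahowald}
0 \ra \Sigma J(d) \ra J(d+1) \ra J(d') \ra 0, \qquad d' = 2i+\varepsilon.
\end{equation}
Note that $p(d'-1) \leq d-1$.

A spectrum is \emph{spacelike} if, after $p$--completion, it is a wedge summand of a suspension spectrum. Smash products and suspensions of finite spacelike spectra are spacelike. For $d \geq 2$ there is a finite $p$--torsion spectrum $T(d)$ with the following properties \cite{glm, hunter kuhn}.
\begin{itemize}
\item[(T1)] $H^*(T(d)) \cong J(d)$.
\item[(T2)] $T(d)$ is spacelike, and $H_*(\Oinfty T(d)) \ra H_*(T(d))$ is onto.
\item[(T3)] If $U$ is finite and spacelike, then $[T(d),U] \ra \Hom_A(H^*(U),J(d))$ is onto.
\end{itemize}
By a \emph{pinch map} we mean any map $T(d) \ra S^d$ which is nonzero on $H_d$. These exist by (T3).

\subsection{Synthetic spectra}

We use Pstr\k{a}gowski's stable symmetric monoidal $\infty$--category of $H\Z/p$--synthetic spectra \cite[\S4]{pstragowski}; see also \cite[\S9]{bhs}. It receives a fully faithful symmetric monoidal functor $\nu$ from spectra. Its unit is $\Sy = \nu S$.

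We grade by stem and filtration. Thus $\Sy^{k,b} = \Sigma^{-b}\nu S^{k+b}$, $\Sigma^{k,b}Y = \Sy^{k,b} \otimes Y$, and $\pi_{k,b}(Y) = [\Sy^{k,b},Y]$. The categorical suspension is $\Sigma = \Sigma^{1,-1}$. There is a map $\tau: \Sy^{0,-1} \ra \Sy$, and there are cofiber sequences
\begin{equation} \label{tau seq}
\Sigma^{0,-j}\Sy/\tau \ra \Sy/\tau^{j+1} \ra \Sy/\tau^j.
\end{equation}
We need two facts.

\begin{itemize}
\item[(S1)] An $A_*$--comodule $V$ determines a synthetic spectrum, also denoted $V$. Short exact sequences give cofiber sequences, and increasing unions give colimits. The comodule $\Z/p$ gives $\Sy/\tau$, and $V \otimes \nu X$ corresponds to $V \otimes H_*(X)$. For a finite spectrum $U$ there is a natural isomorphism
$$ [\Sigma^{k,b}\nu U, V] \cong \Ext_{A_*}^{b,b+k}(H_*(U),V). $$
\item[(S2)] If $U$ is finite, a map $f: U \ra X$ has Adams filtration at least $s$ if and only if $\nu f = \tau^s \tilde f$ for some $\tilde f: \Sigma^{0,s}\nu U \ra \nu X$.
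\end{itemize}

Fact (S1) comes from the description of $\Sy/\tau$--modules in terms of comodules. For (S2), recall that there are cofiber sequences
$$ \Sigma^{0,1}\nu X(i+1) \ra \nu X(i) \ra \nu(H\Z/p \sm X(i)), $$
in which $\tau$ times the first map is $\nu$ of $X(i+1) \ra X(i)$. So a lift of $f$ to $X(s)$ gives an $\tilde f$. Conversely, $[\Sigma^{0,b}\nu U, \nu(H\Z/p \sm Y)] = 0$ for all $b>0$ and all $Y$. Hence any $\tilde f$ lifts to $\Sigma^{0,s}\nu X(s)$, and $\nu$ is fully faithful.

Given $\alpha \in F_s\pi_d(X)$, we write $\tilde\alpha \in \pi_{d,s}(\nu X)$ for any class with $\tau^s\tilde\alpha = \nu\alpha$.

\section{The proof of Theorem \ref{main thm}} \label{proof sec}

\subsection{The proof, assuming a tower and three lemmas}

The main ingredient is the following tower. It depends on an integer $n$, which we omit from the notation.

\begin{prop} \label{tower prop}
Let $n \geq 0$. There are synthetic spectra $Z_0=0, Z_1, \dots, Z_n$, and, for $0 \leq j<n$, maps of cofiber sequences
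$$
\xymatrix{
\Sigma^{0,-j}\Sy/\tau \ar[r] \ar[d] & \Sy/\tau^{j+1} \ar[r] \ar[d]^{u_{j+1}} & \Sy/\tau^j \ar[d]^{u_j} \\
\Sigma^{0,-j}V(n-j) \ar[r] & Z_{j+1} \ar[r] & Z_j }
$$
in which the left vertical map is induced by the inclusion $\Z/p \subset V(n-j)$.
\end{prop}

Let $Q_j$ be the cofiber of $u_j$. Then $Q_0=0$, and there are cofiber sequences
\begin{equation} \label{Q seq}
\Sigma^{0,-j}\bar V(n-j) \ra Q_{j+1} \ra Q_j.
\end{equation}
We map $\nu X$ to $Z_j \otimes \nu X$ using the composite $\Sy \ra \Sy/\tau^j \ra Z_j$.

The first lemma adapts Theorem \ref{kuhn thm} to maps out of $T(d)$.

\begin{lem} \label{tail lem}
Let $X$ be $(c-1)$--connected, with $c \in \Z$. Let $\alpha \in \pi_d(X)$ with $d \geq 2$, and let $\rho: T(d) \ra S^d$ be a pinch map. Suppose that $\alpha\rho$ has Adams filtration at least $f$, and that $d<(c+k(2p-3))\,p^{f-k}$ for some $0 \leq k \leq f$. Then $h_*(\alpha)=0$.
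\end{lem}

The second is a form of the well known connectivity estimate for the derived functors of destabilization; compare \cite{lz, powell}.

\begin{lem} \label{ext lem}
Let $b \geq 0$ and $d \geq 2$, and let $N$ be a comodule which is zero in degrees below $e$. If $d \leq p^b(e-2)$, then $\Ext_{A_*}^{b,b+1}(H_*(T(d)),N)=0$.
\end{lem}

The third says when a pinch map is stably trivial over $A(m)$.

\begin{lem} \label{free lem}
Let $m \geq 1$ and $w_m = 2mp^{m+1}+2$. In homology, a pinch map $T(w_m) \ra S^{w_m}$ factors through a finite projective $A(m)_*$--comodule.
\end{lem}

Proposition \ref{tower prop} is proved in \S\ref{tower sec}, and the lemmas in \S\ref{lemma sec}. Assuming them, we obtain the vanishing criterion behind all of our results.

\begin{thm}[Comparison Theorem] \label{comparison thm}
Let $X$ be $(c-1)$--connected, let $\alpha \in F_s\pi_d(X)$ with $s \geq 1$ and $d \geq 2$, and let $0 \leq \ell \leq n$. Suppose that
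\begin{itemize}
\item[(a)] $d \leq p^{s+j-1}(q_{n-j}+c-2)$ for $0 \leq j<\ell$;
\item[(b)] $d<(c+k(2p-3))\,p^{s+\ell-k}$ for some $0 \leq k \leq s+\ell$;
\item[(c)] for some pinch map $\rho$, the composite
$$ \Sigma^{0,s}\nu T(d) \xrightarrow{\nu\rho} \Sy^{d,s} \xrightarrow{\tilde\alpha} \nu X \ra Z_\ell \otimes \nu X $$
is null.
\end{itemize}
Then $h_*(\alpha)=0$. If $X$ is connective and $\ell=n$, then {\rm (a)} and {\rm (b)} hold whenever
\begin{equation} \label{range}
d<(2p-3)\,p^{s+n-1}.
\end{equation}
\end{thm}

\begin{proof}
Write $T=T(d)$. By (S1), for $0 \leq j<\ell$ we have
$$ [\Sigma^{0,s}\nu T,\ \Sigma^{-1}\Sigma^{0,-j}\bar V(n-j) \otimes \nu X] \cong \Ext_{A_*}^{s+j-1,s+j}(H_*(T),\bar V(n-j) \otimes H_*(X)). $$
The comodule $\bar V(n-j) \otimes H_*(X)$ is zero in degrees below $q_{n-j}+c$. So this group vanishes, by (a) and Lemma \ref{ext lem}. It now follows from (\ref{Q seq}) that $[\Sigma^{0,s}\nu T, \Sigma^{-1}Q_\ell \otimes \nu X]=0$. Therefore
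$$ [\Sigma^{0,s}\nu T,\ \Sy/\tau^\ell \otimes \nu X] \ra [\Sigma^{0,s}\nu T,\ Z_\ell \otimes \nu X] $$
is injective, and (c) implies that $\tilde\alpha \circ \nu\rho$ is divisible by $\tau^\ell$. By (S2), $\alpha\rho$ has Adams filtration at least $s+\ell$. Then (b) and Lemma \ref{tail lem} give $h_*(\alpha)=0$.

For the last statement, take $c=0$. Then (\ref{range}) is condition (b) with $k=1$. It implies (a) because $q_m-2 \geq (2p-3)p^m$ for $m \geq 1$.
\end{proof}

Next we show that condition (c) is automatic when $d$ is large compared to $n$.

\begin{prop} \label{nil prop}
Let $n,s \geq 1$, and suppose that $d \geq w_1+\dots+w_n$. Then condition {\rm (c)} holds with $\ell=n$, for every spectrum $X$ and every $\alpha \in F_s\pi_d(X)$.
\end{prop}

\begin{proof}
Let $U_0=S^d$. For $0 \leq j<n$, put $m=n-j$ and
$$ U_{j+1} = \Sigma^{-w_m}U_j \sm T(w_m). $$
Smashing with a pinch map gives a map $U_{j+1} \ra U_j$. We claim that, for $0 \leq j \leq n$, the composite
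$$ g_j: \Sigma^{0,s}\nu U_j \ra \Sy^{d,s} \xrightarrow{\tilde\alpha} \nu X \ra Z_j \otimes \nu X $$
is null.

This is clear for $j=0$. Suppose that $g_j$ is null. Then the map $\Sigma^{0,s}\nu U_j \ra Z_{j+1} \otimes \nu X$ lifts to the fiber $\Sigma^{0,-j}V(m) \otimes \nu X$. By (S1) and change of rings, a lift is an element of
$$ \Ext_{A(m)_*}^{s+j,s+j}(H_*(U_j),H_*(X)). $$
By Lemma \ref{free lem}, $H_*(U_{j+1}) \ra H_*(U_j)$ factors through the tensor product of a finite projective $A(m)_*$--comodule with a finite comodule, and this is again projective. Since $s+j>0$, the lift pulls back to zero on $U_{j+1}$. Hence $g_{j+1}$ is null, proving the claim.

Finally, $U_n = S^{e} \sm T(w_n) \sm \dots \sm T(w_1)$, where $e = d-(w_1+\dots+w_n) \geq 0$. So $U_n$ is spacelike, and $U_n \ra S^d$ is an isomorphism on $H_d$. By (T3) there is a map $T(d) \ra U_n$ which is nonzero on $H_d$. Its composite with $U_n \ra S^d$ is the required pinch map.
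\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm}]
Suppose that $\alpha \in F_s\pi_d(X)$, that $d \geq 2$, and that $h_*(\alpha) \neq 0$. Let $n \geq 0$ be the least integer satisfying (\ref{range}). By the Comparison Theorem, condition (c) fails for $\ell=n$. Since $Z_0=0$, we have $n \geq 1$. The minimality of $n$ and Proposition \ref{nil prop} now give
$$ (2p-3)\,p^{s+n-2} \leq d < \sum_{m=1}^n (2mp^{m+1}+2) \leq \frac{2np^{n+2}}{p-1}. $$
Therefore
$$ n > \tfrac12 (p-1)(2p-3)\,p^{s-4} \geq p^{s-\kappa}. $$
As $s \geq \kappa$, the right side is an integer, so $n \geq p^{s-\kappa}+1$. We conclude that $d \geq p^{s+n-2} \geq p^{\,s-1+p^{s-\kappa}}$.
\end{proof}

\subsection{Construction of the tower} \label{tower sec}

\begin{proof}[Proof of Proposition \ref{tower prop}]
Suppose that $u_0,\dots,u_j$ have been constructed, with $j<n$, and put $m=n-j \geq 1$. Let $\delta$ be the composite
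$$ \Sy/\tau^j \ra \Sigma\Sigma^{0,-j}\Sy/\tau \ra \Sigma\Sigma^{0,-j}V(m), $$
where the first map is the boundary map of (\ref{tau seq}). It suffices to extend $\delta$ over $u_j$. Indeed, we then define $Z_{j+1}$ to be the fiber of the extension, and $u_{j+1}$ to be the induced map of fibers.

Put $W = \Sigma^2\Sigma^{0,-j}V(m) = \Sigma^{2,-j-2}V(m)$. The obstruction to extending $\delta$ is the composite
$$ o: Q_j \ra \Sigma(\Sy/\tau^j) \xrightarrow{\Sigma\delta} W. $$

We give $Q_j$ a cell structure. By (\ref{Q seq}), it is a finite iterated extension of the objects $\Sigma^{0,r-j}\bar V(m+r)$, for $1 \leq r \leq j$. Filter $\bar V(m+r)$ by degree. Each basis element, of degree $e$ say, contributes a copy of $\Sigma^{e,r-j}\Sy/\tau$, and hence the two cells $\Sy^{e,r-j}$ and $\Sy^{e+1,r-j-2}$. Here
$$ e \geq q_{m+r} = 2(p-1)p^{m+r} \geq 2^r p^{m+1}. $$
The groups of maps from these two cells to $W$ are, respectively,
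$$ G = \Ext_{A(m)}^{r+2,\,e+r}(\Z/p,\Z/p) \quad\text{and}\quad G' = \Ext_{A(m)}^{r,\,e+r-1}(\Z/p,\Z/p). $$
They lie in stems $e-2$ and $e-1$.

We apply Lemma \ref{line lem}. Since $e-1>r(p^{m+1}-2)$, the group $G'$ is always zero. The group $G$ is zero whenever $e \geq (r+2)p^{m+1}$. This inequality holds in each of the following cases:
\begin{itemize}
\item $r \geq 2$, because then $2^r \geq r+2$;
\item $r=1$ and $p$ is odd, because then $e \geq 4p^{m+1}$;
\item $r=1$, $p=2$, and $e \neq 2^{m+2}$, because then $e \geq 3\cdot 2^{m+1}$.
\end{itemize}

The class of objects $Y$ with $[Y,W]=0$ is closed under extensions. It also contains the colimit of any sequence $0 = Y_0 \ra Y_1 \ra \cdots$ whose successive cofibers it contains: the maps $[\Sigma Y_{i+1},W] \ra [\Sigma Y_i,W]$ are then onto, so there is no $\lim^1$ term. Thus $o=0$ if $p$ is odd or $j=0$.

Now let $p=2$ and $j \geq 1$. Exactly one cell has not been dealt with. It is the first cell $\Sy^{e,1-j}$, with $e=2^{m+2}$, in the subobject $\Sigma^{0,1-j}\bar V(m+1)$ of $Q_j$. The cofiber of $\Sy^{e,1-j} \ra Q_j$ is built from the other cells, so it admits no essential map to $W$. It is therefore enough to show that $o$ is null on this cell.

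Because $\delta$ factors through $\Sigma\Sigma^{0,-j}\Sy/\tau$, the restriction of $o$ to this cell lies in the image of
$$ \Ext_A^{3,\,2^{m+2}+1}(\Z/2,\Z/2) \ra \Ext_{A(m)}^{3,\,2^{m+2}+1}(\Z/2,\Z/2). $$
By \cite{wang}, $\Ext_A^{3,*}(\Z/2,\Z/2)$ is spanned by the products $h_xh_yh_z$, of internal degree $2^x+2^y+2^z$, and the classes $c_i$, of internal degree $11\cdot 2^i$. In internal degree $2^{m+2}+1$ it is thus spanned by $h_0h_{m+1}^2$. As $h_{m+1}$ restricts to zero on $A(m)$, the displayed map is zero. So $o=0$ in this case as well.
\end{proof}

\subsection{Proof of the lemmas} \label{lemma sec}

\begin{proof}[Proof of Lemma \ref{tail lem}]
Write $T=T(d)$. The map $H_d(QS^d) \ra H_d(S^d)$ is an isomorphism. By (T2), it follows that $\Oinfty\rho$ is onto on $H_d$. Hence $h_*(\alpha)$ lies in the image of $\Oinfty(\alpha\rho)_*$, and it suffices to show that this map is zero on $H_d$.

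Since $J(d)$ is Bockstein acyclic, the $H\Z$--module $H\Z \sm T$ is a wedge of suspensions of $H\Z/p$. Thus $[T,H\Z \sm Y]$ is annihilated by $p$ for every spectrum $Y$. Also, the composite $S(1) \ra S \ra H\Z$ is divisible by $p$, because it becomes null in $H\Z/p$.

Let $\bar S$ be the fiber of $S \ra H\Z$. As we are working $p$--locally, $\bar S$ is $(2p-4)$--connected. Given $f \geq 1$ and a map $T \ra X(f) = S(1) \sm X(f-1)$, the last paragraph shows that the composite
$$ T \ra X(f) \ra X(f-1) \ra H\Z \sm X(f-1) $$
is null. So $T \ra X(f-1)$ lifts to $\bar S \sm X(f-1) = (\bar S \sm X)(f-1)$.

Repeating this step $k$ times, we factor $\alpha\rho$ as
$$ T \ra Y(f-k) \ra Y \ra X, \qquad Y = \bar S^{\sm k} \sm X. $$
The spectrum $Y$ is $(c'-1)$--connected, where $c'=c+k(2p-3)$. By hypothesis $0<d<c'p^{f-k}$, and in particular $c'>0$. Theorem \ref{kuhn thm} now shows that $H_d(\Oinfty Y(f-k)) \ra H_d(\Oinfty Y)$ is zero.
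\end{proof}

\begin{proof}[Proof of Lemma \ref{ext lem}]
Put $E^b(k,d) = \Ext_A^b(\Sigma^{k+1-b}\Z/p,J(d))$. We show, by induction on $b$, that
\begin{equation} \label{E claim}
E^b(k,d)=0 \quad\text{whenever } 1 \leq d \leq p^bk.
\end{equation}
For $b=0$ this holds because $J(d)$ is zero above degree $d$.

Let $b \geq 1$ and $1 \leq d \leq p^bk$. The inclusion $\Sigma J(d) \ra J(d+1)$ induces a map $E^b(k,d) \ra E^b(k+1,d+1)$. Either this is an isomorphism, or (\ref{mahowald}) gives an exact sequence
$$ E^{b-1}(k,d') \ra E^b(k,d) \ra E^b(k+1,d+1). $$
Here $d'-1 \leq (d-1)/p<p^{b-1}k$, so the first group is zero by induction. In both cases the map is injective. The pair $(k+1,d+1)$ again satisfies the inequality in (\ref{E claim}). Hence $E^b(k,d)$ embeds in
$$ E^b(k+i,d+i) = \Ext_A^b(\Sigma^{k+1-b}\Z/p,\ \Sigma^{-i}J(d+i)) $$
for every $i \geq 0$.

This group depends only on the part of $\Sigma^{-i}J(d+i)$ in degrees at least $k+1-b$. For large $i$, that part agrees with the corresponding part of $\Sigma^dA^{\vee}$, where $A^{\vee}$ is the graded dual of $A$. Since $A^{\vee}$ is an injective $A$--module and $b \geq 1$, the group is zero. This proves (\ref{E claim}).

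By duality, $\Ext_{A_*}^{b,b+1}(H_*(T(d)),\Sigma^{e'}\Z/p) = E^b(e'-2,d)$, and this is zero for all $e' \geq e$. The comodule $N$ is a filtered union of finite subcomodules, each an iterated extension of such comodules $\Sigma^{e'}\Z/p$. As $H_*(T(d))$ is finite, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{free lem}]
The top degree of $A(m)$ is spanned by the Milnor basis element $\theta$ dual to
$$ \prod_{i=1}^{m+1}\xi_i^{2^{m+2-i}-1} \ \ (p=2), \qquad \tau_0\cdots\tau_m\prod_{i=1}^m \xi_i^{p^{m+1-i}-1} \ \ (p \text{ odd}). $$
Let $t$ be the degree of $\theta$, and let $e$ be its excess. By \cite{kraines}, $e$ is computed by counting 1 for each factor $\xi_i$ when $p=2$, and by counting 1 for each $\tau_i$ and 2 for each $\xi_i$ when $p$ is odd. So each factor with index $i$ contributes $2^i$ to $t+e$ in the first case, and $2p^i$ in the second. Summing gives $t+e = 2mp^{m+1}+2 = w_m$ in both cases.

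If $\iota$ generates the free unstable module on a class of degree $e$, then $\theta\iota$ is a nonzero element of degree $w_m$. By the defining property of $J(w_m)$, there is a class $x \in J(w_m)^e$ with $\theta x \neq 0$. After scaling $x$, the map induced in cohomology by the pinch map is the composite of $A(m)$--module maps
$$ \Sigma^{w_m}\Z/p \xrightarrow{\ \theta\ } \Sigma^eA(m) \xrightarrow{\ x\ } J(w_m). $$
Now dualize, recalling that the finite Hopf algebra $A(m)$ is self-injective.
\end{proof}

\section{Finite spectra} \label{apps sec}

If $H_*(X)$ is bounded above, condition (c) of the Comparison Theorem can be checked with a vanishing line.

\begin{lem} \label{finite lem}
Let $X$ be bounded below, with $H_i(X)=0$ for $i>a$. Let $s \geq 1$ and $0 \leq \ell \leq n$. Then $\pi_{d,s}(Z_\ell \otimes \nu X)=0$ if $d-a \geq sp^{n+1}$. If $p$ is odd and $s=3$, it is enough that $d-a \geq 2(p+1)p^n$.
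\end{lem}

\begin{proof}
For $0 \leq j<\ell$, the contribution of the $j$th layer is
$$ \pi_{d,s}(\Sigma^{0,-j}V(n-j) \otimes \nu X) \cong \Ext_{A(n-j)_*}^{s+j,\,s+j+d}(\Z/p,H_*(X)). $$
Filtering $H_*(X)$ by degree, we see that this group is zero provided that $\Ext_{A(n-j)}^{s+j,*}(\Z/p,\Z/p)$ is zero in all stems $\geq d-a$. The first statement follows from Lemma \ref{line lem}, since $(s+j)p^{n-j+1} \leq sp^{n+1}$. For the second, use the last part of that lemma when $j=0$, and the inequality $(3+j)p^{n-j+1} \leq 4p^n$ when $j \geq 1$.
\end{proof}

\subsection{Proof of the Bounded Filtration Theorem}

Let $s=3$ if $p$ is odd, and let $s=6$ if $p=2$. Let $n \geq 0$ be the least integer satisfying (\ref{range}). By the Comparison Theorem, it suffices to show that $\pi_{d,s}(Z_n \otimes \nu X)=0$. This is trivial if $n=0$.

If $n \geq 1$, then $d \geq (2p-3)p^{s+n-2}$, and by hypothesis $d-a \geq \frac89 d$. For $p=2$ we get
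$$ d-a \geq \tfrac89\, 2^{n+4} \geq 6\cdot 2^{n+1}. $$
For odd $p$ we get
$$ d-a \geq \tfrac89(2p-3)\,p^{n+1} \geq 2(p+1)p^n. $$
In both cases Lemma \ref{finite lem} applies. \qed

\subsection{Proof of Theorem \ref{conj thm}}

Suppose that the cells of $X$ lie in dimensions between $c$ and $a$, where $c \leq 0$. Choose $m_0 \geq 1$ with $p^{m_0} \geq 2-c$. Then $q_m+c-2 \geq p^m$ for all $m \geq m_0$. Next choose $s \geq 1-c$ so large that
$$ s\,p^{\,m_0-c+2-s} \leq \tfrac12. $$

Let $d \geq \max\{2,2a\}$. Let $n \geq m_0-1$ be the least integer such that $d<p^{s+n-m_0+c}$, and put $\ell = n-m_0+1$. We check the hypotheses of the Comparison Theorem.

Condition (a) holds because $d<p^{s+n-1}$, and $n-j \geq m_0$ for $j<\ell$. Condition (b) holds with $k=1-c$, since then $c+k(2p-3) \geq 1$ and $s+\ell-k = s+n-m_0+c$. Condition (c) is trivial if $\ell=0$. If $\ell \geq 1$, the minimality of $n$ gives $d \geq p^{s+n-m_0+c-1}$, and so
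$$ sp^{n+1} \leq s\,p^{\,m_0-c+2-s}\,d \leq d/2 \leq d-a. $$
Thus (c) holds by Lemma \ref{finite lem}. We conclude that $h_*$ vanishes on $F_s\pi_d(X)$ for all $d \geq \max\{2,2a\}$.

Finitely many positive degrees $d$ remain. In each of them, the convergence of the Adams spectral sequence shows that $F_{s'}\pi_d(X) \subseteq p\,\pi_d(X)$ for large $s'$, and $h_*$ kills multiples of $p$. Increasing $s$ if necessary finishes the proof. \qed

\subsection{The mod $p$ Hurewicz map of $QS^0$} \label{sphere sec}

We prove Theorem \ref{curtis thm}. Let $p$ be odd, and suppose that $\alpha \in \pi_d(S)$, with $d>0$, has $h_*(\alpha) \neq 0$. Then $d \geq 2$. By Theorem \ref{finite thm} with $a=0$, the Adams filtration of $\alpha$ is 1 or 2. In filtration 1 and positive stems, only the multiples of $h_0$ survive \cite{liulevicius}. So suppose that $\alpha$ has filtration 2. It is detected by the reduction $x \in \Ext_A^{2,d+2}(\Z/p,\Z/p)$ of $\tilde\alpha$ modulo $\tau$.

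Miller, Ravenel and Wilson \cite[\S9]{mrw} showed that a permanent cycle of filtration 2 in a positive stem is a multiple of some $b_i$, or of one of the classes in the first column below; see also \cite[\S5.4]{ravenel book}. Here $h_i$ is the class dual to $P^{p^i}$. The third column records our choice of $n$.
$$
\begin{array}{l|l|c}
x & d & n \\ \hline
\text{the class detecting } \alpha_2 & 4p-5 & 0 \\
a_0h_1 \ \ (p=3) & 11 & 1 \\
k_0 & 4p^2-2p-4 & 1 \\
h_0h_i \ \ (i \geq 2) & 2(p-1)(p^i+1)-2 & i
\end{array}
$$
In each row $d<(2p-3)p^{n+1}$, which is (\ref{range}) for $s=2$. We will show that $\tilde\alpha$ maps to zero in $\pi_{d,2}(Z_n)$ in each case. The Comparison Theorem then gives $h_*(\alpha)=0$, which excludes these rows.

For $n=0$ there is nothing to prove. For $n \geq 1$, the image of $\tilde\alpha$ in $\pi_{d,2}(Z_1)$ is the restriction of $x$ to $A(n)$. This is zero for $a_0h_1$ and $h_0h_i$, because $h_n$ restricts to zero on $A(n)$. It is zero for $k_0$ by Lemma \ref{line lem}, because $4p^2-2p-4>2(p^2-2)$. This settles the rows with $n=1$.

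In the last row, the layers with $1 \leq j<n$ contribute the groups $\Ext_{A(n-j)}^{2+j,*}(\Z/p,\Z/p)$ in stem $d$. These vanish by Lemma \ref{line lem}, since $(2+j)p^{n-j+1} \leq 3p^n<d$. Hence $\pi_{d,2}(Z_n) \ra \pi_{d,2}(Z_1)$ is injective, and again $\tilde\alpha$ maps to zero.

It follows that $x$ is a nonzero multiple of some $b_i$. If $p \geq 5$, then $b_i$ does not survive for $i \geq 1$, by Ravenel's theorem \cite{ravenel arf}. In that case any $\alpha$ with $h_*(\alpha) \neq 0$ lies in the stem of $\alpha_1$ or of $\beta_1$, and these elements generate their stems. \qed

\end{document}
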